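# Core tunnels are geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Lackenby and Purcell that the core tunnel of the (1;2)-compression body is isotopic to a geodesic. The proof covers all complete hyperbolic structures. We deduce Adams's conjecture on unknotting tunnels for all but finitely many manifolds of any given bounded geometry. We also disprove the stronger conjecture that the core tunnel is dual to a face of the Ford domain.

## 1. Introduction

Let $C$ be $T^2\times I$ with a 1-handle attached to one side. Its *core tunnel* is the core of the handle, extended to the torus boundary; it is unique up to isotopy. If a handlebody is glued to $C$ along the genus two boundary $\Sigma$, the core tunnel becomes an *unknotting tunnel* of the resulting manifold.

Adams [A1] asked whether unknotting tunnels of hyperbolic manifolds have bounded length, and whether they are isotopic to geodesics. Cooper, Lackenby and Purcell [CLP] answered the first question negatively by studying hyperbolic structures on $C$. A positive answer to the second is known as Adams's conjecture (see [E2]). The best previous results I know are these.

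- It holds for two-cusped manifolds [A1], for the upper and lower tunnels of two-bridge knots [AR], and for tunnels created by generic Dehn filling of a two-cusped tunnel number one manifold [CFP].
- Lackenby and Purcell [LP, Conjecture 1.1] conjectured the analogue for every geometrically finite structure on $C$, and proved it for certain families. Elzenaar [E1] added further examples.
- The analogue fails for compression bodies with two or more handles [BP].

**Theorem A.** *In every complete hyperbolic structure on the interior of $C$, the core tunnel is isotopic to a geodesic.*

**Theorem B.**

1. *Let $M_n$ be pairwise non-isometric one-cusped hyperbolic manifolds with unknotting tunnels $\tau_n$ and maximal cusps of bounded area. Suppose that, based at these cusps, they converge geometrically to a manifold with no further cusp. Then $\tau_n$ is isotopic to a geodesic for large $n$.*
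2. *For each $\varepsilon>0$, Adams's conjecture holds for all but finitely many one-cusped manifolds with systole at least $\varepsilon$ and maximal cusp area at most $1/\varepsilon$.*
3. *Let $M=C\cup_\Sigma H$ with $H$ a handlebody, and let $\mathcal P\subset\Sigma$ be a pants decomposition with $M-\mathcal P$ hyperbolic. After regluing by sufficiently high Dehn twists about all three curves of $\mathcal P$, the tunnel is isotopic to a geodesic.*

Part (3) applies to the examples of [CLP, §4], for which that paper left the question open. Adams's conjecture in full is not proved here.

Lackenby and Purcell also conjectured that the core tunnel is always dual to a face of the Ford domain [LP, §§1, 5]. This is false.

**Theorem C.** *In some geometrically finite structure on $C$, the core tunnel is not dual to any face of the Ford domain.*

To prove Theorem A, we transfer visual measure from the sphere at infinity to the ends of a Bass–Serre tree. A crossing of two lifts of the geodesic would split the ends into two sets, each of measure less than $1/2$. Decomposing visual measure in this way is an idea of Culler and Shalen [CS], and the use of the hyperelliptic involution goes back to [A1]. No computer calculation is used.

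## 2. The tree and its measures

We use the upper half-space model, with points $(z,y)$. Let the structure be $\mathbb H^3/\Gamma$, where $\Gamma=\Lambda*\langle\gamma\rangle$ and $\Lambda\subset\mathbb C$ is a lattice of translations. The geodesic $\tau$ homotopic to the core tunnel lifts to the geodesic $e_0$ from $\infty$ to $\gamma\infty$. Conjugate so that
$$\gamma(z)=a-\frac1{z+a}.$$
Replacing $\gamma$ by $t\gamma$ with $t\in\Lambda$ preserves $\tau$ and adds $t$ to the trace $2a$. So we may assume $|2a|\le|2a+t|$ for all $t\in\Lambda$. Put $\alpha=|a|$, and let $2T$ be the length of a shortest nonzero vector of $\Lambda$.

Define involutions and groups
$$r(z)=-z,\qquad j=\gamma r,\qquad P=\langle\Lambda,r\rangle,\qquad D=\langle r,j\rangle,\qquad G=\langle P,j\rangle .$$
Thus $j(z)=a+1/(z-a)$ reverses $e_0$ and fixes its *midpoint* $x_0=(a,1)$. The map $P*\langle j\rangle\to G$ is injective on the index two subgroup $\Gamma$. Its kernel is therefore finite and normal, hence trivial.

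Let $\mathcal T$ be the Bass–Serre tree of this free product, with vertices $G\infty$ and edges $Ge_0$. The edges are the lifts of $\tau$, and $G$ acts simply transitively on oriented edges. The vertices $\gamma^k\infty$ span a path $L$ with stabilizer $D$. We call the translates of $L$ *lines*. Each edge lies on exactly one line, and the lines through $\infty$ are the $L+t$ with $t\in\Lambda$.

Sections 2–5 prove the following.

**Theorem 1.** *Distinct edges of $\mathcal T$ are disjoint in $\mathbb H^3$. That is, $\tau$ is simple.*

Edges with a common vertex are asymptotic, hence disjoint, so only other pairs need attention.

A *branch* at a vertex $v$ is the set of ends of $\mathcal T$ reached from $v$ through a given edge. A set $S\subset\partial\mathcal T$ is *$K$-wandering*, for a subgroup $K<G$, if $gS\cap S=\emptyset$ for all $g\in K-\{1\}$. For example, a branch at $\infty$ is $P$-wandering. All sets below are Borel.

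**Lemma 2.** *There is a measurable $G$-equivariant map $z\mapsto\pi_z$, defined almost everywhere on $\hat{\mathbb C}$, to the probability measures on $\partial\mathcal T$.*

*Proof.* Identify a vertex or an end with the orientation of all edges towards it. This makes the vertices and ends into a compact metrizable $G$-space. The action of the discrete group $G$ on $\hat{\mathbb C}$ is amenable, so there is an equivariant measurable map to the probability measures on this space [Z, §4.3].

It remains to remove the mass on vertices. Fix an end $\xi$ and a measurable fundamental domain $F$ for $P$ on $\mathbb C$. For every $g\in G$ with $z\in gF$, move the mass at $g\infty$ to $g\xi$. ∎

Define probability measures on $\partial\mathcal T$ by
$$\nu_{(w,y)}(S)=\int_{\mathbb C}\pi_z(S)\,\varphi_y(z-w)\,dA(z),\qquad \varphi_y(z)=\frac{y^2}{\pi(y^2+|z|^2)^2}.$$
Here $\varphi_y(z-w)\,dA$ is visual measure from $(w,y)$, so $\nu_{gx}(gS)=\nu_x(S)$. Write
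$$m_g(x)=\sinh\tfrac12d(x,gx),\qquad \delta_g(x)=\tanh\tfrac12d(x,gx)=\frac{m_g(x)}{\sqrt{1+m_g(x)^2}} .$$

**Lemma 3.**

- (a) $|\nu_x(S)-\nu_x(gS)|\le\delta_g(x)$.
- (b) If $\nu_x(S)\ge\frac12$, then $\nu_{x'}(S)\ge\frac12(1-\tanh d(x,x'))$.
- (c) If $g$ has infinite order and $S$ is $\langle g\rangle$-wandering, then $\nu_x(S)\le\delta_g(x)$. If $S$ is wandering for an infinite dihedral group $\langle g,i\rangle$, where the involution $i$ fixes $x$, then $\nu_x(S)\le\frac12\delta_g(x)$.
- (d) If $S$ is $D$-wandering, then $2\nu_x(S)\le\delta_r(x)+\delta_j(x)$.

*Proof.* A half-space at distance $d$ has visual measure $\frac12(1-\tanh d)$. The difference of the visual measures from two points is positive exactly on one side of their bisector, which gives (a). The density of visual measure from $x'$ relative to $x$ is smallest on the hemisphere at $x$ facing away from $x'$, which gives (b).

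For (c), apply (a) to $\bigcup_{n\ge0}g^nS$. In the dihedral case, apply the result to $S\cup iS$.

For (d), let $S_r$ and $S_j$ be the unions of the sets $wS$ over reduced words $w\in D$ beginning with $r$ and with $j$. Then $rS_r=S\sqcup S_j$ and $jS_j=S\sqcup S_r$. Apply (a) to both and add. ∎

The next lemma interpolates bounds along $e_0$. Put
$$\Psi(E)=\frac8{10+3E+3/E}.$$

**Lemma 4.** *Let $f(Y)=\nu_{(a,\sqrt Y)}(S)$ and $Y_1<Y_2$. Suppose $f(Y_i)\le\Psi(E_i)$, where $E_1,E_2>1$ and $E_1E_2>Y_2/Y_1$. Then $f<\frac12$ on $[Y_1,Y_2]$.*

*Proof.* Averaging over the circles $|z-a|^2=u$ gives
$$f(Y)=\int_0^\infty b(u)k_Y(u)\,du,\qquad 0\le b\le1,\qquad k_Y(u)=\frac{Y}{(Y+u)^2}.$$
Choose $Y_0\in[Y_1,Y_2]$ with $Y_0/Y_1<E_1$ and $Y_2/Y_0<E_2$. The indicator $b_0$ of $I=[Y_0/3,3Y_0]$ gives the function $f_0(Y)=\Psi(Y/Y_0)\le\frac12$, and $f(Y_i)<f_0(Y_i)$.

Fix $Y\in(Y_1,Y_2)$. In the variable $v=1/(Y+u)$,
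$$k_{Y_i}/k_Y=(Y_i/Y)\,(1+(Y_i-Y)v)^{-2}.$$
These two functions are convex, one increasing and one decreasing. So some combination $q=c_1k_{Y_1}+c_2k_{Y_2}-k_Y$ with $c_i>0$ vanishes at both ends of $I$. By convexity, $q\le0$ on $I$ and $q\ge0$ elsewhere. Hence $\int(b-b_0)q\ge0$, which says
$$(f-f_0)(Y)\le\sum_i c_i\,(f-f_0)(Y_i)<0.\qquad∎$$

## 3. Three preliminary cases

**Case 1: $T\le1$.** Let $A$ be the branch at $\infty$ through $e_0$, and let $S$ be any other branch at $\infty$. We show that $\nu_x(S)<\frac12$ for all $x\in e_0$. Let $t\in\Lambda$ be a shortest vector, and define $f$ as in Lemma 4.

For $Y\ge5$, Lemma 3(c) with $g=t$ gives $f(Y)\le1/\sqrt6<\Psi(2.8)$. The set $S$ also lies in a single branch at $a$, so $g=jtj$ gives the same bound for $Y\le1/5$.

Since $jA$ is the complement of $A$, we have $\nu_{x_0}(A)=\frac12$. Also $\cosh d(x_0,t^nx_0)\le1+2n^2$. By Lemma 3(b),
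$$\nu_{x_0}(t^{\pm1}A)>0.028,\qquad \nu_{x_0}(t^{\pm2}A)>0.003.$$
At most one of these four branches is $S$, so $f(1)<0.466<\Psi(1.8)$. Since $1.8\cdot2.8>5$, Lemma 4 applies on $[1/5,1]$ and on $[1,5]$. This proves the assertion.

Now suppose that edges $e,e'$ with no common vertex meet at $x$. Cut $\mathcal T$ at an edge between them. Each of the two resulting sets of ends lies in a branch of the kind just considered, for $e$ or for $e'$. So both have $\nu_x$-measure below $\frac12$, which is impossible.

**Case 2: $T>1$ and $\alpha\ge1$.** The unit hemispheres centred on $\pm a+\Lambda$ are disjoint, and $j$ exchanges the two sides of the one centred at $a$. By ping-pong, the $G$-translates of this hemisphere are disjoint and have dual tree $\mathcal T$. Each edge crosses only its own hemisphere. So edges without a common vertex are disjoint.

**From now on, $T>1$ and $\alpha<1$.** Then $\gamma$ is loxodromic. Two edges of $L$ are disjoint, because their orthogonal projections to the axis of $\gamma$ are disjoint open intervals. It remains to consider edges on distinct lines.

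Write $a=\cosh\ell$ with $\operatorname{Re}\ell>0$, and $s=\sinh\ell$. The isometric spheres of $\gamma^{\pm k}$ have centres $\mp w_k$ and radius $\rho_k$, where
$$w_k=\gamma^k\infty=s\coth k\ell,\qquad \rho_k=|s/\sinh k\ell|,\qquad |w_k^2-s^2|=\rho_k^2 .$$
Put
$$R=\max_{k\ge1}\,(|w_k|+\rho_k).$$
The maximum exists, since the first term is $1+\alpha$ and the terms tend to $|s|<1+\alpha$.

**Case 3: $T>R$.** Let $U$ be a half-ball about $0$ with radius strictly between $R$ and $T$. For $k\ne0$, the element $\gamma^k$ maps the exterior of $U$ into $U$. Every nonzero $t\in\Lambda$ maps $U$ into its exterior.

The union $N$ of the edges of $L$ lies over the disc $|z|\le R$. So $N$ misses $N+t$ and $U+t$ for $t\neq0$. Up to a power of $\gamma$, any other line is $t_1\gamma^{k_1}\cdots t_nL$ with all factors nontrivial. The union of its edges is $N+t_1$ if $n=1$, and lies in $U+t_1$ if $n\ge2$. In both cases it misses $N$.

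## 4. The main estimate

In this section and the next, $\alpha<1<T\le R$. Put
$$\eta=1-\alpha^2,\qquad \sigma=\sinh^2(\operatorname{Re}\ell),\qquad \kappa=|s|^2 .$$
Then $\kappa=\eta+2\sigma$, and $\kappa=|a^2-1|<2$.

If $R>2$, the maximum defining $R$ occurs at some $k\ge2$, so
$$R\le|s|\coth(k\operatorname{Re}\ell/2)\le|s|\coth(\operatorname{Re}\ell).$$
Thus $R^2\sigma\le\kappa(1+\sigma)\le\eta+4\sigma$, that is,
$$\sigma\le\frac{\eta}{R^2-4}\qquad(R>2).\tag{1}$$

For $g=\gamma^k$ and $x=(z,y)$, the matrix norm formula for displacement reads
$$2\cosh d(x,gx)=\rho_k^{-2}\left(2|w_k|^2+2|z|^2+y^2+|s^2-z^2|^2/y^2\right).$$
Since $|w_k|^2\le\rho_k^2+\kappa$, it gives
$$m_g(x_0)\le\frac{\sqrt{1+\sigma}}{\rho_k},\qquad m_g(0,h)\le\frac{h+\kappa/h}{2\rho_k}.\tag{2}$$
If $k$ attains $R$, then
$$2\rho_k=R-\frac{|w_k|^2-\rho_k^2}R\ge R-\frac\kappa R.\tag{3}$$

**Proposition 5.** *Let $x=(a,y)$ with $y\ge1$, and let $S$ be $D$-wandering. Suppose that either $\alpha^2+y^2\le4$ or $S$ is also $P$-wandering. Then $\nu_x(S)<\frac12$.*

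*Proof.* Put $h=\sqrt{\alpha^2+y^2}$. The point of the axis of $r$ nearest to $x$ is $x'=(0,h)$. We have
$$\tanh d(x,x')=\delta_r(x)=\frac\alpha h,\qquad \delta_j(x)=\frac{y^2-1}{y^2+1}.$$

**Step 1: $h\le2$.** By Lemma 3(d), it suffices that $\alpha(1+h^2-\alpha^2)<2h$. This holds at $h=1$ and at $h=2$, hence in between by convexity.

From now on $S$ is also $P$-wandering. Let $t\in\Lambda$ be a shortest vector, and let $g=\gamma^k$, where $k$ attains $R$.

**Step 2: $R\ge7/2$ and $h\ge2$.** By Lemma 3(b) and (c), it suffices to show
$$\min\{\delta_t(x'),\delta_g(x')\}+\alpha/h<1 .$$
If $h\ge R$, the left side is at most $1/\sqrt2+2/7<1$.

Suppose $2\le h\le R$. By (1), $\kappa\le\frac54\eta$, so $\alpha\le1-\eta/2\le1-\frac25\kappa$. By (2) and (3),
$$m_g(x')\le M(\kappa):=\frac{h+\kappa/h}{R-\kappa/R}.$$
For $0\le\kappa\le\frac54$ we have $R-\kappa/R>3$ and $h/R\le M$. Therefore
$$M'=\frac{1/h+M/R}{R-\kappa/R}\le\frac{1+M^2}{3h},$$
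and $M/\sqrt{1+M^2}$ has derivative at most $1/(3h)$. As $\frac13<\frac25$, we obtain
$$\delta_g(x')+\frac\alpha h\le\frac h{\sqrt{h^2+R^2}}+\frac1h .$$
The right side is less than $1$ exactly when
$$2h+3+\frac4{h-1}+\frac1{(h-1)^2}<R^2.$$
This holds at $h=2$ and at $h=R$, hence in between by convexity.

**Step 3: $R\le7/2$.** We apply Lemma 4 with $Y_1=1$ and $Y_2=16R^2/9$. Put $\epsilon=\alpha/R$. Since $R\ge1+\alpha$, we have $\epsilon<\frac12$.

*The bound for $y\ge4R/3$.* On the cylinder $\mathbb C/\mathbb Zt$, let $\Phi(z)=\max_n\varphi_y(z+nt)$. Its integral is $\delta_t(x)=T/\sqrt{T^2+y^2}$. The function $\pi_z(S)$ sums to at most $1$ over almost every $\langle t,r\rangle$-orbit. Hence
$$\nu_x(S)\le\tfrac12\int\max\{\Phi(z-a),\Phi(z+a)\}\le\tfrac12\delta_t(x)+\tfrac\alpha2\int|\partial_e\Phi|,$$
where $e$ is the unit vector in the direction of $a$.

The last integral is that of $|\partial_e\varphi_y|$ over a strip of width $2T$ centred at $0$. It is largest when $e$ points along the strip. Indeed, on each circle about $0$, the arcs inside the strip are then exactly those on which the integrand is largest. Since $T/y\le3/4$,
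$$\nu_x(S)\le\tfrac12\delta_t(x)+\alpha\int_{-T}^T\varphi_y(u)\,du\le0.3+\frac{3\epsilon}{4\pi}\left(\arctan\tfrac34+\tfrac{12}{25}\right)\le\beta,$$
where $\beta=0.3+0.27\epsilon<\frac12$. This settles $y\ge4R/3$.

Put $E_2=4.55-4.5\epsilon>2.3$. Then $\beta\le\Psi(E_2)$, because
$$10+3E_2+3/E_2\le25-13.5\epsilon=40-50\beta\le8/\beta .$$

*The bound for $y=1$.* We have $m_\gamma(x_0)=\alpha$. Put $\mu=\max\{1/\alpha,\ 1/m_g(x_0)\}>1$. Lemma 3(c) with $i=j$ gives
$$\nu_{x_0}(S)\le\frac1{2\sqrt{1+\mu^2}}\le\Psi(3.94\mu).$$
The last inequality holds because, for $\mu\ge1$,
$$16\sqrt{1+\mu^2}\ge\tfrac{16}3(2+\sqrt5\,\mu)\ge10+11.82\mu+0.762/\mu.$$

*Comparing the bounds.* Since $3.94\cdot0.452>16/9$, Lemma 4 finishes the proof once we show
$$\mu E_2>0.452R^2.\tag{4}$$
The right side is less than $2.29$ at $R=9/4$ and less than $5.54$ at $R=7/2$. For $R\le9/4$, (4) follows from $E_2>2.3$. For $9/4\le R\le7/2$, it suffices to bound $\mu E_2$ below by a concave function of $R$ that exceeds these two values at the endpoints.

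If $\alpha R\le9/4$, then $\mu\ge4R/9$, so $\mu E_2\ge2R-4.5/R$. The endpoint values are $2.5$ and $5.71\ldots$

If $\alpha R>9/4$, then $0\le\eta\le\eta_0:=1-5/R^2$. By (1)–(3),
$$\mu\ge\frac R2\left(1-\frac\kappa{R^2}-\frac\sigma2\right)\ge\frac R2(1-c\eta),\qquad c=\frac{3R^2-4}{2R^2(R^2-4)} .$$
Moreover $c\eta_0\le\frac18$, since with $X=R^2$ this is the inequality $(X-2)(X-7)^2+18-X\ge0$. Using $\alpha\le1-\eta/2$, we get
$$\mu E_2\ge\tfrac12(1-c\eta)(4.55R-4.5+2.25\eta).$$
This is concave in $\eta$, so we need only consider $\eta=0$ and $\eta=\eta_0$. The resulting bounds are concave in $R$:

| | Lower bound | $R=9/4$ | $R=7/2$ |
|---|---|---|---|
| $\eta=0$ | $\frac12(4.55R-4.5)$ | $2.86\ldots$ | $5.71\ldots$ |
| $\eta=\eta_0$ | $\frac7{16}(4.55R-2.25-11.25/R^2)$ | $2.52\ldots$ | $5.58\ldots$ |

This proves (4). ∎

## 5. Completion of the proof of Theorem 1

Suppose that edges $e\subset L$ and $e'\subset L'$, with $L'\ne L$, meet at $x$. Let $p$ be the endpoint of a closed half of $e$ containing $x$. Define $p'$ likewise for $e'$. Then $p\neq p'$. By transitivity on oriented edges, Proposition 5 applies to $(e,p)$ and to $(e',p')$, with the corresponding stabilizers in place of $D$ and $P$.

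We choose a partition $\partial\mathcal T=S\sqcup S'$ in which $S$ is wandering for the stabilizer of $L$, and $S'$ for the stabilizer of $L'$.

If $L\cap L'=\emptyset$, cut at an edge between the lines, and let $S$ be the side of $L'$. Then $S$ lies in one branch leaving $L$, and in one branch at $p$. So $\nu_x(S)<\frac12$ by Proposition 5. Symmetrically $\nu_x(S')<\frac12$, a contradiction.

Otherwise the lines share one vertex. We may assume that it is $\infty$, that $L'=L+t_0$, and, by symmetry, that $p\ne\infty$. Choose a real linear functional $\chi$ on $\mathbb C$ with $\chi(t_0)=1$. Let $S$ be the union of the branches at $\infty$ along the lines $L+t$ with $\chi(t)>\frac12$, and let $S'$ be its complement.

The only nontrivial element fixing $\infty$ and preserving $L$ is $r$, which sends $L+t$ to $L-t$. The corresponding element for $L'$ sends $L+t$ to $L+2t_0-t$. So $S$ and $S'$ are wandering as required.

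Since $S$ lies in one branch at $p$, we have $\nu_x(S)<\frac12$. Hence $\nu_x(S')>\frac12$. Proposition 5 now forces $p'=\infty$ and
$$x=(t_0\pm a,\,y),\qquad \alpha^2+y^2>4 .$$
In particular, both endpoints of $e$ are finite. Let $\pm w_k$ be one of largest modulus, and put $\theta=|t_0|>2$. Half-balls about $0$ are convex, so
$$|w_k|^2\ge(\theta-\alpha)^2+y^2>\theta^2-2\alpha\theta+4>4.\tag{5}$$
Hence $\rho_k^2>2$ and $R>2+\sqrt2$. By (1), $\kappa\le\frac43\eta$.

The union of the two branches at $\infty$ along $L$ is $\Lambda$-wandering, and its complement is $\langle\gamma\rangle$-wandering. By Lemma 3(c), $\delta_{t_0}+\delta_{\gamma^k}\ge1$ everywhere. At the point $(0,\sqrt3\,\theta/2)$ we have $\delta_{t_0}=\frac12$, so $m_{\gamma^k}\ge1/\sqrt3$ there. By (2), $\rho_k\le\frac34\theta+\kappa/\theta$. Therefore
$$|w_k|^2\le\rho_k^2+\kappa\le\tfrac9{16}\theta^2+3\kappa\le\tfrac9{16}\theta^2+4-4\alpha^2 .$$
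Together with (5), this gives
$$\tfrac7{16}\theta^2-2\alpha\theta+4\alpha^2<0.$$
But this quadratic form is positive definite. Theorem 1 is proved. ∎

## 6. Proof of Theorem A

We use a standard fact.

> (★) Let $\Sigma'$ be a closed orientable surface of genus at least two. A connected surface of genus two separating the ends of $\Sigma'\times\mathbb R$ is isotopic to a level.

Indeed, such a surface has degree one over $\Sigma'$. So it cannot be compressed, and Waldhausen's classification of incompressible surfaces in products applies.

When the isometric spheres of $\gamma^{\pm1}$ and their translates have disjoint closures, the Ford domain displays $\tau$ as the core tunnel [CLP, §3]. The space of minimally parabolic geometrically finite structures on $C$ is path connected, by Bers, Kra and Maskit; see [CLP, §2]. Along a path, the metrics vary continuously [Mar], and $\tau$ stays simple by Theorem 1. So $\tau$ moves by a proper isotopy, and it is the core tunnel in all these structures.

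Now let $N$ be any complete structure. Choose a standard core $K\cong C$ of the complement of the rank two horocusp, large enough to contain the compact part of $\tau$. By the strong form of the density theorem [NS; see also O], $N$ is a strong limit of minimally parabolic geometrically finite manifolds $N_i$. These are structures on $C$, since their group is $\mathbb Z^2*\mathbb Z$.

For large $i$, the core $K$ embeds almost isometrically in $N_i$. Since $\tau$ is simple, a small adjustment makes the embedding carry $\tau$ to the corresponding geodesic $\tau_i$. The exterior of the cusp and $\tau_i$ in $N_i$ is $\Sigma\times[0,\infty)$, and the genus two boundary of $K$ separates its two ends. By (★), $K$ is a regular neighbourhood of the union of the cusp torus and $\tau$. So $\tau$ is the core tunnel. ∎

## 7. Proof of Theorem B

### Part (1)

Let $X$ be the limit. It has infinite volume, since otherwise $M_n\cong X$ for large $n$.

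The Heegaard surface $\Sigma_n$ of $\tau_n$ is strongly irreducible, as it has genus two and $M_n$ is hyperbolic. By [FP, Lemma 3.8], it has a sweepout whose level surfaces have area less than $13$. That lemma rests on the Pitts–Rubinstein min–max theorem (see [KLS]), and is needed only for parts (1) and (2). We cut these surfaces down to bounded size, in the spirit of [Mah].

Outside its cusp, the thin part of $X$ consists of uniformly separated compact tubes. Collapse small neighbourhoods of the tubes, take the distance from the cusp, and smooth it. This gives a 1-Lipschitz function $\phi$, proper outside the cusp, whose regular levels lie in the thick part.

Let $K_u$ be the component of $\{\phi\le u\}$ containing the cusp, together with its bounded complementary components. For large $n$ we regard $K_u$ as a subset of $M_n$.

**Claim.** *For each $u$ there is $u^*$ such that, for large $n$, some surface $F$ isotopic to $\Sigma_n$ bounds a compression body $C_F$ with $K_u\subset C_F\subset K_{u^*}$. For two values $u$ and $v>u^*$, the two surfaces can be chosen to cobound a product.*

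*Proof.* Fix a large constant $b$. Choose $V>\operatorname{vol}K_{u+b+2}+10$, and then $u'$ with $\operatorname{vol}K_{u'}>V+10$. Take the sweepout surface $F_0$ whose cusp side has volume $V$.

By the coarea formula, $F_0$ meets some level of $\phi$ in $(u+1,u+b+1)$, and some level in $(u'+1,u'+b+1)$, in curves of total length $O(1/b)$. Cover these curves by disjoint embedded balls of total radius $O(1/b)$. Surger $F_0$ along its circles of intersection with the boundary spheres, innermost first.

A sphere or torus in $M_n$ bounds a region whose fundamental group has abelian image. Such a region carries a unit vector field of divergence at least $2$, namely the gradient of a Busemann function or of the distance from an axis. So its volume is at most half its boundary area. Applying this outside the small balls, the regions bounded by the spheres and tori just produced have a union of volume less than $7$.

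Both sides of $F_0$ have volume greater than $10$, so a genus two component $F$ survives. The surgeries on it were therefore inessential. Hence $F$ is isotopic to $\Sigma_n$, and $|\operatorname{vol}C_F-V|<8$.

Outside the small balls, $F$ misses both chosen levels. Each complementary component in $X$ of a set $K_w$ has infinite volume. So for fixed $w$ and large $n$, the inclusion $F\subset K_w$ implies $C_F\subset K_w$. The volume of $C_F$ now rules out both $F\subset K_{u+b+2}$ and $F\cap K_{u'}=\emptyset$. Hence $K_u\subset C_F\subset K_{u'+b+2}$.

For two values, take both surfaces from the same sweepout and surger them together. Inessential surgeries preserve the isotopy class of the pair. ∎

By the Claim, every loop in $X$ is homotopic into one fixed $K_{u^*}$. So $\pi_1X$ is finitely generated, and $X$ is tame by Agol and Calegari–Gabai.

Take $u$ so large that $K_u$ contains a standard core. Since $F$ is connected, $X$ has only one end besides the cusp. By (★), $F$ is a level of that end. Thus $X$ is a structure on $C$, and $C_F$ is a standard core.

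By Theorem A, the core tunnel of $X$ is a simple geodesic, which we may assume lies in $K_u$. It is then the core tunnel of $C_F$, so it is isotopic to $\tau_n$ in $M_n$. For large $n$, a small isotopy makes it geodesic in $M_n$.

### Part (2)

An infinite sequence of distinct exceptions would have a geometrically convergent subsequence. The systole bound prevents new cusps in the limit. This contradicts part (1).

### Part (3)

In $M-\mathcal P$, the two pairs of pants of $\Sigma-\mathcal P$ are isotopic to totally geodesic surfaces [A2]. So the side corresponding to $C$ is the convex core of a complete structure on $C$. By Theorem A, its core tunnel is a simple geodesic in its interior.

The reglued manifolds are Dehn fillings of $M-\mathcal P$. By Thurston's Dehn surgery theorem, they converge geometrically to it as the three twisting numbers grow. A small isotopy again makes the tunnel geodesic. ∎

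## 8. Proof of Theorem C

The construction is suggested by the criterion in [CFP] for a tunnel in a generic Dehn filling to be canonical.

**A group with three rank two cusps.** Let $\zeta=e^{6i/5}$. The unit discs centred on the lattice $\Lambda_0=\langle2,2\zeta\rangle$ have disjoint interiors. Let $\iota(z)=-1/z$. The only closed cycle of tangency points is $\{\pm1\}$, and its cycle transformation is parabolic. By Poincaré's theorem, $\langle\Lambda_0,\iota\rangle=\Lambda_0*\langle\iota\rangle$ is discrete and geometrically finite.

The words of even length in its three generators form the group
$$\Gamma_1=\langle f,g,u\mid[u,fg]\rangle,$$
where
$$f(z)=2-\frac1z,\qquad g(z)=-\frac1{z+2},\qquad u(z)=z+2+2\zeta .$$
Here $fg(z)=z+4$. Since $\zeta$ is transcendental, every parabolic element stays parabolic as $\zeta$ varies. By Marden's stability theorem [Mar], we may perturb $\zeta$ so that $|\zeta|<1$, keeping $\Gamma_1$ geometrically finite with the same presentation.

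The elements $f$ and $g$ generate non-conjugate rank one cusp groups, fixing $p=1$ and $q=-1$. By Maskit's second combination theorem [Mas, VII.E], adjoining sufficiently long translations enlarges them to rank two groups $\Lambda_1$ and $\Lambda_2$. The result is a geometrically finite group
$$\Gamma_2=\langle\Lambda_1,\Lambda_2,u\mid[u,fg]\rangle .$$

Let $H$ be a horoball at $p$. The horoball $u^{-1}H$ has the same Euclidean size, and its centre is at distance $2|\zeta|<2=|p-q|$ from $q$. Now conjugate so that $q=\infty$ and $p=0$. Then $u^{-1}H$ has larger diameter than $H$.

Choose a basis $\lambda,\lambda'$ of $\Lambda_2$ with $|\lambda|/2$ greater than the covering radius of $\Lambda_2$. Some $\Lambda_2$-translate $H'$ of $u^{-1}H$ is then centred closer to $\lambda/2$ than $H$ is.

**Filling.** Fill two cusps of $\mathbb H^3/\Gamma_2$, along $u(fg)^n$ and $\lambda'\lambda^n$. By [FPS, Theorem 1.3], for large $n$ the result is hyperbolic with the same end invariants, so it is geometrically finite. By the same theorem, the bilipschitz distortion on thick parts tends to $1$, so the holonomies converge to the inclusion of $\Gamma_2$.

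The filled group is $\Lambda_1*\langle\lambda\rangle$. So the filled manifold is a structure on $C$, with $\gamma=\lambda$.

**The dual face is empty.** The Ford face dual to the tunnel consists of the points for which $H$ and $\gamma H$ are both nearest horoballs in the orbit of $H$. This set is convex and invariant under the involution $j$ of §2. If it is nonempty, it therefore meets the axis of $j$.

As $n\to\infty$, the involution $j$ tends to $z\mapsto\lambda-z$, whose axis is the vertical line over $\lambda/2$. Along a geodesic with arclength parameter $v$, the signed distance to a horoball has the form $\log(Ae^v+Be^{-v})$. For the limit axis and a horoball of diameter $d$ centred at $w$,
$$A=\frac1d,\qquad B=\frac{|w-\lambda/2|^2}d .$$
Both coefficients are strictly smaller for $H'$ than for $H$. They vary continuously, so this remains true for large $n$. Then every point of the axis of $j$ is closer to $H'$ than to $H$, and the face is empty. ∎

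## References

- [A1] C. Adams, *Unknotting tunnels in hyperbolic 3-manifolds*, Math. Ann. 302 (1995).
- [A2] C. Adams, *Thrice-punctured spheres in hyperbolic 3-manifolds*, Trans. AMS 287 (1985).
- [AR] C. Adams, A. Reid, *Unknotting tunnels in two-bridge knot and link complements*, Comment. Math. Helv. 71 (1996).
- [BP] S. Burton, J. Purcell, *Geodesic systems of tunnels in hyperbolic 3-manifolds*, Algebr. Geom. Topol. 14 (2014).
- [CFP] D. Cooper, D. Futer, J. Purcell, *Dehn filling and the geometry of unknotting tunnels*, Geom. Topol. 17 (2013).
- [CLP] D. Cooper, M. Lackenby, J. Purcell, *The length of unknotting tunnels*, arXiv:0812.0858.
- [CS] M. Culler, P. Shalen, *Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds*, J. AMS 5 (1992); *Margulis numbers for Haken manifolds*, arXiv:1006.3467.
- [E1] A. Elzenaar, *Changing topological type of compression bodies through cone manifolds*, arXiv:2411.17940.
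- [E2] A. Elzenaar, *Kleinian groups with tunnel number one*, arXiv:2611.28339.
- [FP] D. Futer, J. Purcell, *Explicit Dehn filling and Heegaard splittings*, arXiv:1204.3617.
- [FPS] D. Futer, J. Purcell, S. Schleimer, *Effective drilling and filling of tame hyperbolic 3-manifolds*, arXiv:2104.09983.
- [KLS] D. Ketover, Y. Liokumovich, A. Song, *On the existence of minimal Heegaard surfaces*, arXiv:1911.07161.
- [LP] M. Lackenby, J. Purcell, *Geodesics and compression bodies*, arXiv:1302.3652.
- [Mah] J. Maher, *Heegaard gradient and virtual fibers*, arXiv:math/0411219.
- [Mar] A. Marden, *The geometry of finitely generated Kleinian groups*, Ann. of Math. 99 (1974).
- [Mas] B. Maskit, *Kleinian Groups*, Springer, 1988.
- [NS] H. Namazi, J. Souto, *Non-realizability and ending laminations: proof of the density conjecture*, Acta Math. 209 (2012).
- [O] K. Ohshika, *Realising end invariants by limits of minimally parabolic, geometrically finite groups*, arXiv:math/0504546.
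- [Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
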